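\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Lie}{\mathcal L}
\newcommand{\E}{\mathcal E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Analyticity outside codimension two]{Analyticity of the free boundary outside a set of codimension two in the fully nonlinear mean-field theory of superconductivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The free boundary in the superconductivity problem $F(D^2u)=\chi_{\{\nabla u\neq0\}}$ is shown to be a real analytic hypersurface outside a closed set of Hausdorff dimension at most $n-2$. This holds in every dimension for every convex, analytic, fully nonlinear uniformly elliptic operator. No sign or thickness condition is imposed and the bound is sharp. The main step is a strong unique continuation theorem at singular points.
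\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{eq}
F(D^2u)=\chi_\Omega\quad\text{a.e. in }G,\qquad \Omega=\{\nabla u\neq0\},
\end{equation}
where $G\subset\R^n$ is open, $n\ge2$, $u\in W^{2,n}_{loc}(G)$, and $F$ is convex, real analytic and uniformly elliptic. The free boundary is $\Gamma=\partial\Omega\cap G$, and $K=G\setminus\Omega$. Caffarelli and Salazar \cite{CS} studied such equations as a stationary form of the mean-field model of superconducting vortices \cite{CRS}. The components of $K$ are the vortex patches, and $u$ may take different values on different patches. Solutions of the obstacle problem, with or without a sign condition, also satisfy \eqref{eq}.

Figalli and Shahgholian \cite{FS} proved that $u\in C^{1,1}_{loc}$, and that $\Gamma$ is $C^1$ where $K$ is thick at all points and scales. They left the regularity of $\Gamma$ without this assumption open. Indrei showed that $\Gamma$ meets a flat fixed boundary with zero data non-transversally, first in the plane \cite{I1} and later in higher dimensions \cite{I2}. These results do not describe the singular part of $\Gamma$.

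For the Laplacian in the plane, Sakai \cite{Sa1,Sa2} described all singularities by means of the Schwarz function. In higher dimensions the regular points for the Laplacian were treated in \cite{CSS}, and the singular set was recently covered by countably many $C^1$ manifolds of dimension at most $n-1$ \cite{CFLW}. Its finer structure is listed as an open problem in \cite{JS}. If $u\ge0$ solves the obstacle problem, the singular set for the Laplacian lies locally in a $C^\infty$ hypersurface up to a set of dimension $n-2$ \cite{FZ}, see also \cite{FSe,FRS}, and the top stratum for convex $F$ lies locally in a $C^{1,\alpha}$ hypersurface \cite{SY}. Covering theorems do not limit the size of the singular set inside the hypersurface. With a $C^\infty$ right-hand side it can be an arbitrary closed subset of a hyperplane \cite{Sch}.

Let $\Gamma_1$ be the set of points near which $K$ is one closed side of an analytic hypersurface. Let $\Gamma_2$ be the set of points near which $K$ is itself an analytic hypersurface, as for $u=x_n^2/2$. Both sets are relatively open in $\Gamma$.

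\begin{thm}\label{main}
If $u$ solves \eqref{eq}, then the relatively closed set $\Gamma_*=\Gamma\setminus(\Gamma_1\cup\Gamma_2)$ has Hausdorff dimension at most $n-2$. Moreover $\Gamma_2$ is relatively closed in $G$, and it is empty if $G$ is a ball and $K$ is compact.
\end{thm}

\begin{thm}\label{ucp}
Let $u$ solve \eqref{eq}. Suppose that $u-u(x_0)-\phi^2$ vanishes to infinite order at $x_0\in G$, where $\phi\in C^\infty$, $\phi(x_0)=0$ and $\nabla\phi(x_0)\ne0$. Then $x_0\in\Gamma_2$. In particular $u$ is analytic near $x_0$.
\end{thm}

Quadratic polynomials of rank two show that $n-2$ is optimal. For nonlinear $F$ and $n\ge3$ both theorems appear to be new even when $u\ge0$. A bound of the same kind for the one-phase Bernoulli problem along a given analytic boundary is in \cite{FSV}. In Theorem \ref{ucp} no analytic hypersurface is given, and one has to be produced.

The difference between $u$ and an analytic approximation is essentially the potential of a nonnegative measure concentrated near an analytic hypersurface. The even Taylor coefficients of the spherical means of this potential, taken inside the hypersurface, dominate the moments of the measure. For a hyperplane and the Laplacian this sign is the one used in \cite[Lemma 1.3.3]{GP}. The curved version with variable coefficients is proved in \S4. In \S5 it drives a Newton iteration with two consequences: infinite-order contact forces decay faster than $\exp(-r^{-\beta})$ for every $\beta$, and such decay is possible only on $\Gamma_2$. The dimension bound in \S6 follows the scheme of linearization and dimension reduction in \cite{FSe,FRS,FZ}. The monotonicity formulas used there are not available for \eqref{eq}, and compactness comes instead from a null Lagrangian.

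\section{Preliminaries}

The operator has the following properties.
\begin{itemize}
\item $F(0)=0$.
\item $\lambda_0\tr Y\le F(X+Y)-F(X)\le\lambda_1\tr Y$ for $Y\ge0$, where $0<\lambda_0\le\lambda_1$.
\item $F$ is convex and real analytic.
\end{itemize}

Write $x=(x',x_n)$, and $B_r'$ for discs in $\R^{n-1}$. Let $P_r(M)$ be the class of solutions in $B_r$ with $|D^2u|\le M$. Constants $c,C$ depend on $n,F,M$, and further dependence is shown by a subscript. Set
$$u_{x,r}(y)=r^{-2}\big(u(x+ry)-u(x)\big),\qquad u_r=u_{0,r}.$$
Let $\mathbb P$ be the set of homogeneous quadratic polynomials with $F(D^2p)=1$, and let $K^*\subset K$ be the support of $\chi_K\,dx$. The following facts are used throughout.

\smallskip
(a) Solutions are locally $C^{1,1}$, and $\max_{\partial B_r(x)}u\ge u(x)+cr^2$ for $x\in\overline\Omega$ \cite[Theorem 1.2, Lemma 3.1]{FS}. Since $D^2u=0$ a.e. in $K$, the class $P_r(M)$ is closed under $C^1$ convergence.

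(b) A solution of $F(D^2h)=1$ in $B_1$ with bounded $L^2$ norm extends holomorphically, with uniform bounds, to a fixed complex neighborhood of any compact subset of $B_1$ \cite{CC,M}. The difference of two solutions satisfies a linear elliptic equation with analytic coefficients. Entire solutions with bounded Hessian are quadratic polynomials.

(c) The \emph{replacement} of $u$ in $B_r$ is the solution of $F(D^2h)=1$ with $h=u$ on $\partial B_r$. By the ABP estimate, $|u-h|\le Cr|K\cap B_r|^{1/n}$.

(d) If $|D^2f|\le C$ in $B_d(x)$, then
\begin{equation}\label{int1}
|\nabla f(x)|\le C\|f\|_{L^1(B_d(x))}^{1/(n+2)}+Cd^{-n-1}\|f\|_{L^1(B_d(x))}.
\end{equation}
If $d\le1$ and $|D^mf|\le C_md^{-m}$ in $B_d$ for all $m\ge0$, then
\begin{equation}\label{int2}
\|f\|_{C^2(B_{d/2})}\le Cd^{-C}\|f\|_{L^1(B_d)}^{0.99}.
\end{equation}

(e) (Two constants theorem.) A holomorphic function on the unit disc that is bounded by $1$, and by $\epsilon$ on a real segment, is bounded by $\epsilon^\omega$, where $\omega$ is the harmonic measure of the segment. For $[-\sigma,\sigma]$ one has $\omega(s)\ge c/\log(2/\sigma)$ when $|s|\le1/2$. For the diameter, $\omega(s)\to1$ as $s\to0$.

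\smallskip
If $n$ is even, add a dummy variable and add the new diagonal entry to $F$. This multiplies $\Gamma_1,\Gamma_2,\Gamma_*$ by a line. It is therefore assumed that \emph{$n\ge3$ is odd}.

If $p\in\mathbb P$ has rank one, a linear change of variables $\Phi$ with $|\Phi|+|\Phi^{-1}|\le C$ gives
\begin{equation}\label{norm}
p=\tfrac12x_n^2,\qquad A:=e_n\otimes e_n,\qquad F(A)=1,\qquad DF(A)\text{ is a positive multiple of }I.
\end{equation}

\section{Blow-ups and the regular set}

\begin{prop}\label{saddle}
Suppose $u_k\in P_1(M)$ converge uniformly to a non-convex quadratic polynomial $p$ with $F(D^2p)=1$. Then $0\notin K^*(u_k)$ for large $k$.
\end{prop}

\begin{proof}
The operator $\tilde F(X)=\max\{F(X)-1,\min\{\lambda_{\min}(X),0\}\}$ is continuous and nondecreasing. It vanishes at $0$ and on $\{F=1\}$. Hence $\tilde F(D^2u_k)=0$ a.e., and in the viscosity sense by Bony's maximum principle. Near $D^2p$ one has $\tilde F=F-1$. Savin's theorem \cite[Theorem 1.1]{Sav} states that for a degenerate elliptic operator which vanishes at $0$, and is smooth and uniformly elliptic near $0$, viscosity solutions small in $L^\infty(B_1)$ are small in $C^{2,\alpha}(B_{1/2})$. Apply it to $u_k-p$. Then $D^2u_k\ne0$ in $B_{1/2}$, so $|K(u_k)\cap B_{1/2}|=0$.
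\end{proof}

\begin{prop}\label{convex}
(i) An entire solution with bounded Hessian is convex or belongs to the class of quadratic polynomials with $F(D^2p)=1$.

(ii) If $u_k\in P_1(M)$ converge to a convex function, then $D^2u_k\ge-o(1)I$ a.e. on compact subsets of $B_1$.
\end{prop}

\begin{proof}
(i) The argument is that of \cite[Proposition 3.2]{FS}, with Proposition \ref{saddle} in place of thickness. By (b) assume $K^*\ne\emptyset$. Suppose $-m=\inf\lambda_{\min}(D^2u)<0$, and take a minimizing sequence $x_k\notin K^*$. Rescale by $\dist(x_k,K^*)$ about a nearest point of $K^*$. After a rotation, a limit $v$ satisfies $D^2v\ge-mI$, and $\partial_{11}v=-m$ at a point outside $K^*(v)$.

Let $W$ be the component of $\R^n\setminus K^*(v)$ containing this point. Since $F$ is convex, $\partial_{11}v$ is a supersolution of the linearized equation, so it equals $-m$ in $W$. Then $D^2v\,e_1=-me_1$, so $\partial_1v=-m(x_1-a)$ in $W$ and $\partial W\subset\{x_1=a\}$. If $W$ is a half-space, then $\nabla v=0$ on $\partial W$ forces $D^2v=-me_1\otimes e_1$ in $W$, contrary to $F(D^2v)=1$. Hence $W\supset\{x_1\ne a\}$, and $v$ is a non-convex quadratic polynomial. This contradicts Proposition \ref{saddle}.

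(ii) Suppose $\lambda_{\min}(D^2u_k(x_k))\le-m<0$ with $x_k\notin K^*(u_k)$ in a compact set. By (b), $\dist(x_k,K^*(u_k))\to0$. The same rescaling gives a non-convex entire solution. By (i) it is a polynomial, which again contradicts Proposition \ref{saddle}.
\end{proof}

\begin{prop}\label{dich}
If $x_0\in\Gamma\setminus\Gamma_1$, then $\dist(u_{x_0,r},\mathbb P)\to0$ in $C^1(B_1)$ as $r\to0$.
\end{prop}

\begin{proof}
Call $K$ thick if the minimal diameter of $K\cap B_r(z)$ is at least a fixed multiple of $r$ for all $z\in\Gamma$ and all $r$ under consideration. Three results of \cite{FS} are needed.
\begin{itemize}
\item A nonconstant entire solution with bounded Hessian and thick $K$ has the form $c+c'(x\cdot\nu-a)_+^2$ (Proposition 3.2).
\item If $C'\partial_eu-|\nabla u|^2\ge-\epsilon_0$ in $B_1$, with $\epsilon_0$ universal, then $C'\partial_eu-|\nabla u|^2\ge0$ in $B_{1/2}$ (Lemma 4.2).
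\item If $K$ is thick near $x_0$ at small scales, then $\Gamma$ is a $C^1$ graph near $x_0$ (Theorem 1.3).
\end{itemize}

Suppose a blow-up $v$ at $x_0$ is not in $\mathbb P$. Then $v$ is convex, and the convex set $K(v)$ has interior points. A blow-up of $v$ at $0$ is a blow-up of $u$. It is nonconstant by (a), and its critical set is convex and contains an open cone. By the first result it equals $c'(x\cdot\nu)_+^2$. By the second, $\partial_eu\ge0$ near $x_0$ for all unit vectors with $e\cdot\nu\ge1/2$.

Every limit of $u_{z_k,r_k}$, with $z_k\in\Gamma$ near $x_0$ and $r_k\to0$, inherits this monotonicity. It is therefore not in $\mathbb P$. So it is convex, and constant on the cone generated by the vectors $-e$. By (a) and compactness, $K$ is thick near $x_0$, and $\Gamma$ is a $C^1$ graph with $K$ below it. Then $u-u(x_0)\ge0$ solves the obstacle problem with a thick contact set, and $\Gamma$ is analytic near $x_0$ by \cite{L,KN}. Thus $x_0\in\Gamma_1$.
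\end{proof}

\section{Complex extension and positivity}

For $z=x+iv\in\C^n$ consider the real disc $\mathbb D(z)=\{x+\xi:\xi\perp v,\ |\xi|\le|v|\}$, and put $\|z\|=\max_{y\in\mathbb D(z)}|y|$. This is the Lie norm, a norm on the complex vector space $\C^n$ \cite{Mo}. Its balls about $0$ are denoted by $\Lie_r$, and by $\Lie_r'$ in $\C^{n-1}$. If $z=z_1e+z_2e'$ with $e,e'$ real and orthonormal, then $\|z\|=\max|z_1\pm iz_2|$. In that case $\mathbb D(z)$ meets the plane of $e,e'$, identified with $\C$, in the segment from $z_1+iz_2$ to $\overline{z_1-iz_2}$.

The next statement is a quantitative form of a classical continuation principle, cf. \cite{BS}. Its proof combines Lewy's reduction to a wave equation with Ovsyannikov's iteration.

\begin{prop}\label{ext}
For every $d>0$ there are $\kappa,b,C_d>0$ with the following property. Let $|z|\le3$, and let $Z$ be the convex hull of $\mathbb D(z)\cup\{z\}$. Suppose $a=(a_{ij})$ and $f$ are holomorphic in the complex $d$-neighborhood of $Z$, with $|a-I|\le\kappa$ and $|f|\le1$. If $a_{ij}\partial_{ij}w=f$ and $|w|\le1$ in the real $d$-neighborhood of $\mathbb D(z)$, then $w$ extends holomorphically to the $b$-neighborhood of $Z$, and $|w|\le C_d$ there.
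\end{prop}

\begin{proof}
Take $z=ite_1$ and write points as $(z_1,z'')$. By interior analytic regularity, $w$ is holomorphic and bounded in the complex $5b$-neighborhood of $\mathbb D(z)$ for some $b=b(d)$. For $|z_1|<b$, the vector $V(\tau,z'')=(i\partial_1w,\nabla''w)(z_1+i\tau,z'')$ solves, for small $\tau$,
$$\partial_\tau V=\mathcal AV+\mathcal BV+\tilde f.$$
Here $\mathcal A(V_0,V'')=(\operatorname{div}V'',\nabla''V_0)$ is the wave system, $\mathcal B$ is of first order in $z''$ with coefficients $O(\kappa)$, and $\tilde f$ is bounded.

For $0\le\tau\le t$ and $b\le s\le2b$, let $X_{\tau,s}$ be the space of holomorphic $L^2$ functions on
$$\{|\operatorname{Re}z''|<t-\tau+s,\ |\operatorname{Im}z''|<s\}.$$
By the energy inequality on each real slice, the propagator of $\mathcal A$ is a contraction $X_{\tau',s}\to X_{\tau,s}$ for $\tau'\le\tau$. By Cauchy's estimates, $\mathcal B:X_{\tau,s}\to X_{\tau,s'}$ has norm at most $C\kappa/(s-s')$. Using $m$ equal decrements of $s$, the $m$-th term of Duhamel's series is at most $C_d(C\kappa m/b)^m/m!$ in $X_{\tau,b}$. The series converges for small $\kappa$, and its sum is holomorphic in $(z_1,z'')$.

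The same estimate gives uniqueness. Applied to $(\partial_\tau-i\partial_{z_1})V$, it shows that $V$ is a function of $z_1+i\tau$ and $z''$. Hence $V$ continues the gradient of $w$.
\end{proof}

The continuation to $x+iv$ is along the segment from $x$, so it is single valued. In particular, if the data are holomorphic in $\Lie_1$ and $\kappa\le\kappa(\eta)$, then bounded solutions in $B_1$ extend to $\Lie_{1-\eta}$ with a bound $C_\eta$.

For $f$ analytic near $0\in\R^{n-1}$, let $\ell_j(f)$ be the coefficient of $s^j$ in the mean of $f(s\theta)$ over $\theta\in S^{n-2}$. If $\Sigma$ is the graph of $g$, write $f|_\Sigma(x')=f(x',g(x'))$. Let $E_0(x,y)=c_n|x-y|^{2-n}$ be the fundamental solution of $-\Delta$.

\begin{prop}\label{pos}
There is $c=c(n)>0$, and for each small $\eta$ there is $\kappa>0$, such that the following holds. Let $j\ge2$ be even and $y=(y',y_n)$ with $|y'|=1$, $|y_n|\le\kappa$. Let $a$ and $g$ be holomorphic in $\Lie_{1+2\eta}$ and $\Lie'_{1+2\eta}$ respectively, real at real points, with
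$$|a-I|\le\kappa,\qquad|\nabla g|\le\kappa,\qquad|y_n-g(y')|\le\kappa/j.$$
If $a_{il}\partial_{il}E=-\delta_y$ and $|E-E_0(\cdot,y)|\le\kappa E_0(\cdot,y)$ in $B_{1+2\eta}$, then $\ell_j(E|_\Sigma)\ge c/j$.
\end{prop}

\begin{proof}
After a rotation and a small translation, $y=e_1$. Below, $o(1)$ refers to $\kappa\to0$ with $\eta$ fixed, uniformly in $j$. Let $I(s)$ and $I_0(s)$ be the means of $E(s\theta,g(s\theta))$ and $E_0((s\theta,0),y)$. Then
$$I_0(s)=c_n\,{}_2F_1\big(\tfrac{n-2}2,\tfrac12;\tfrac{n-1}2;s^2\big),$$
and the coefficient of $s^j$ is at least $c/j$. It suffices to show that $I$ is holomorphic for $|s|\le1-1/j$ and that
\begin{equation}\label{II0}
|(I-I_0)''(s)|\le o(1)|1-s^2|^{-2}.
\end{equation}
Indeed, Cauchy's formula on $|s|=1-1/j$ then bounds the $j$-th coefficient of $I-I_0$ by $o(1)/j$. Both functions are even and real, so take $s=re^{i\alpha}$ with $0\le r\le1$ and $0\le\alpha\le\pi/2$.

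Write $\theta=\cos\phi\,e_1+\sin\phi\,\omega$, with $\omega\in S^{n-3}$ and weight $\sin^{n-3}\phi$. For small $s$ the interval $0\le\phi\le\pi$ can be deformed into the contour
$$\phi=\psi-i\tau,\qquad\tau=\tfrac\eta4\sin\psi,\qquad0\le\psi\le\pi.$$
On this contour put $\zeta=s\theta$ and $\varrho=|1-s|+\psi$. Then $\|\zeta\|\le1+\eta/2$, $|\zeta-y|\le C\varrho$, and
$$(\zeta-y)\cdot(\zeta-y)=\big(1-re^{\tau+i(\alpha+\psi)}\big)\big(1-re^{-\tau+i(\alpha-\psi)}\big).$$
Each factor has modulus at least $c_\eta\varrho$. This is clear for $r\le1/2$. For $r\ge1/2$ the first factor is at least $c(|1-re^\tau|+\alpha+\psi)$, and the second at least $c(1-r+\tau+|\alpha-\psi|)$.

Moreover $y\notin\mathbb D(\zeta)$ when $\varrho>0$. This says that $e^{-i\psi}$ is not on the segment from $re^{\tau+i\alpha}$ to $re^{-\tau-i\alpha}$. For $\psi=0,\pi$ this holds since the segment lies in the closed unit disc and $e^{-i\psi}$ is not an endpoint. For $0<\psi<\pi$ it is clear if $\alpha=0$. If $\alpha>0$, the part of the segment in the lower half-plane joins $re^{-\tau-i\alpha}$ to $r\cos\alpha/\cosh\tau$, so it lies in the open unit disc.

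It follows that $E$ continues to the balls $|z-\zeta|<c_\eta\varrho$, continuously in $(s,\psi,\omega)$, with
\begin{equation}\label{EE0}
|E(z)-E_0(z,y)|\le o(1)\varrho^{2-n}.
\end{equation}
Where $\varrho$ is bounded below, the discs $\mathbb D(\zeta)$ stay away from $y$, and \eqref{EE0} follows from Proposition \ref{ext} and Vitali's theorem. For small $\varrho$ use Hadamard's fundamental solution \cite[Book II]{H}. Since $n$ is odd, it has the form $W\Theta^{(2-n)/2}$, where $\Theta$ is the squared geodesic distance from $y$ in the metric $a^{-1}$. The construction is by majorants, so $W$ and $\Theta$ are holomorphic and bounded in a complex ball about $y$ whose radius depends only on $\eta$. There $W=c_n+o(1)$ and $\Theta=(z-y)\cdot(z-y)+o(1)|z-y|^2$. The function $E-W\Theta^{(2-n)/2}$ solves the equation across $y$ and is $o(1)$, hence is holomorphic and $o(1)$ in a smaller complex ball. Now $|(z-y)\cdot(z-y)|\ge c_\eta\varrho^2$ gives \eqref{EE0}. The two continuations agree where $\varrho$ is comparable to this radius, since both use the branch which is principal at $\zeta$.

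If $|s|\le1-1/j$, then $\varrho\ge1/j$, so $|g(\zeta)|\le C\kappa\varrho$. This persists when $s$ is moved by a small multiple of $\varrho$. Hence the deformed integral continues $I$, and Cauchy's estimate gives
$$\big|\partial_s^2\big(E(\zeta,g(\zeta))-E_0((\zeta,0),y)\big)\big|\le o(1)\varrho^{-n}.$$
Finally $\int_0^\pi\psi^{n-3}\varrho^{-n}\,d\psi\le C|1-s|^{-2}$, which proves \eqref{II0}.
\end{proof}

\section{Unique continuation}

In this section \eqref{norm} is assumed. The failure of $K$ to be a hypersurface through $0$ is measured by
$$\delta(u)=|K\cap(B_1'\times(-1,1))|+|\nabla u(0)|+\sup_{|x'|<1}\ \min_{|x_n|\le1}|\nabla u(x',x_n)|.$$
A \emph{$(k,\sigma,\kappa)$-approximation} of $u\in P_\rho(M)$ in $B_\rho$ is a holomorphic function $Q$ on $\Lie_\rho$, real at real points, such that $|D^2Q-A|\le\kappa$ and
$$\frac1{|B_r|}\int_{B_r}|u-Q|\le\rho^2(r/\rho)^k\qquad\text{for }\sigma\le r\le\rho.$$

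\begin{prop}\label{newton}
There are $\sigma_0,c_0,C_0>0$ such that for every $\eta\in(0,1)$ there are $\kappa,k_0$ with the following property. Suppose $u$ has a $(k,\sigma,\kappa/2)$-approximation in $B_\rho$ with $k\ge k_0$. Let $m\ge0$ be an integer, $k_m=(9/8)^mk$ and $\rho_m=(1-\eta)^m\rho$. If $\sigma\le\sigma_0\rho_m$ and $\delta(u_{4\sigma})\le(\sigma/\rho)^{C_0k_m}$, then
$$\delta(u_{\rho_m/4})\le e^{-c_0k_m}.$$
\end{prop}

\begin{proof}
Let $\eta$ be small and $u(0)=0$. Let $Q$ be a $(k,\sigma,\kappa')$-approximation in $B_1$, with $\kappa'\le\kappa$, $\sigma\le\sigma_0$ and $\delta(u_{4\sigma})\le\sigma^{C_0k}$. It will be shown that
\begin{itemize}
\item[(i)] $\delta(u_{1/4})\le e^{-c_0k}$;
\item[(ii)] $u$ has a $(9k/8,\sigma,\kappa'+e^{-\eta k/2})$-approximation in $B_{1-C\eta}$.
\end{itemize}
The proposition follows by renaming $\eta$, rescaling and iterating. Put $r_i=1-i\eta$ and $w=u-Q$. Powers of $k$ and constants $C_\eta$ are absorbed by taking $k_0$ large.

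\smallskip
\emph{Step 1: the approximate free boundary.} By \eqref{int1},
\begin{equation}\label{gradw}
|\nabla w(x)|\le C_\eta r^{k/(n+2)}\qquad\text{if }|x|\le r_1r,\quad\sigma\le r\le1.
\end{equation}
In particular $|\nabla Q(0)|\le\sigma^{ck}$. The equation $\partial_nQ(z',g(z'))=0$ defines a holomorphic function $g$ on $\Lie'_{r_1}$ with $|\nabla g|\le C\kappa$ and $|g(0)|\le\sigma^{ck}$. Let $\Sigma$ be its graph. A real point $x$ is at vertical distance at most $2|\partial_nQ(x)|$ from $\Sigma$. Hence \eqref{gradw} gives
\begin{equation}\label{strip}
|y_n-g(y')|\le k^{-3}|y|\qquad\text{for }y\in K,\quad\sigma/2\le|y|\le r_2,
\end{equation}
and also $|K\cap B_{1/2}|\le e^{-ck}$.

Over each $x'\in B_\sigma'$ there is a point $x^*$ with $|x_n^*|\le4\sigma$ and $|\nabla u(x^*)|\le\sigma^{C_0k}$. By \eqref{gradw} it lies within $\sigma^{ck}$ of $\Sigma$, and $|(\nabla Q)|_\Sigma|\le\sigma^{ck}$ on $B_\sigma'$. Applying (e) on the complex lines $s\theta$ gives $|(\nabla Q)|_\Sigma|\le e^{-ck}$ on $B'_{1/4}$. Together with \eqref{gradw} this proves (i).

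\smallskip
\emph{Step 2: a positive measure.} Let $L=DF(D^2Q):D^2$ and $f=1-F(D^2Q)$. Then
$$Lw=f-\mu,\qquad\mu=\chi_K+F(D^2u)-F(D^2Q)-Lw.$$
By convexity $0\le\mu\le C$, and $\mu\le C|D^2w|^2$ off $K$. After dividing $L,f,\mu$ by a constant, the coefficients of $L$ are $C\kappa$-close to $I$ on $\Lie_1$.

Let $S=\{|y_n-g(y')|\le2k^{-3}|y|\}$. If $y\notin S$ and $\sigma\le|y|\le r_4$, then the ball of radius $k^{-3}|y|/4$ about $y$ misses $K$, by \eqref{strip}. So (b) and \eqref{int2} give
\begin{equation}\label{off}
\mu(y)\le(|y|/r_1)^{3k/2}.
\end{equation}

Let $h$ be the replacement of $u$ in $B_{4\sigma}$. For $C_0$ large and $\sigma_0$ small, (c) and (d) give
\begin{equation}\label{inner}
\|u-h\|_{C^1(B_{2\sigma})}\le\sigma^{3k},\qquad\|h-Q\|_{C^2(B_{2\sigma})}\le\sigma^{0.9k}.
\end{equation}
Since $F(D^2h)=1$, one has $\mu=-L(u-h)+O(|D^2(h-Q)|^2)$. Testing with a cutoff function yields
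\begin{equation}\label{mass}
\int_{B_\sigma}\mu\le\sigma^{1.7k}.
\end{equation}

\smallskip
\emph{Step 3: a Taylor coefficient.} Levi's parametrix method \cite{Mi} gives a fundamental solution of $-L$ in $B_{r_1}$ with $|E(x,y)-E_0(x,y)|\le C_\eta\kappa E_0(x,y)$. Write
$$u=H+N+Z\ \text{ in }B_{r_4},\qquad N=\int_{B_{r_4}\setminus B_\sigma}E(\cdot,y)\mu(y)\,dy,\qquad Z=\int_{B_\sigma}E(\cdot,y)\mu(y)\,dy.$$
Then $L(H-Q)=f$. By Proposition \ref{ext}, the following functions are holomorphic with the indicated bounds:
\begin{equation}\label{hol}
|H|\le C_\eta\ \text{ in }\Lie_{r_5},\qquad|E(\cdot,y)|\le C_\eta|y|^{2-n}\ \text{ in }\Lie_{r_1|y|}.
\end{equation}
Fix an even integer $j$ with $9k/8\le j\le6k/5$. The claim of this step is
\begin{equation}\label{coef}
\big|\ell_j\big((H+N)|_\Sigma\big)\big|\le1.
\end{equation}

Let $|x'|<\sigma/8$ and take $x^*$ as in Step 1. By \eqref{inner}, $|x_n^*-g(x')|\le C\sigma^{0.9k}$. The function
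$$x_n\mapsto(\nabla'h+\nabla g(x')\partial_nh)(x',x_n)$$
is $O(\sigma^{3k})$ at $x_n^*$. The same expression with $Q$ in place of $h$ has zero derivative at $x_n=g(x')$, by the definition of $g$. So the derivative of the displayed function is $O(\sigma^{0.9k})$ between $x_n^*$ and $g(x')$. Hence $|\nabla(h|_\Sigma)|\le C\sigma^{1.8k}$ on $B'_{\sigma/8}$.

The function $H+N-Q$ is bounded by $C$ and solves $L(H+N-Q)=f$ in $B_\sigma$. So $H+N$ is holomorphic and bounded in a complex $c\sigma$-neighborhood of $B_{\sigma/2}$. By \eqref{inner}, \eqref{mass} and \eqref{int2}, $\|h-H-N\|_{C^1(B_{\sigma/4})}\le\sigma^{1.6k}$. Thus $\frac d{ds}(H+N)|_\Sigma(s\theta)$ is $O(\sigma^{1.6k})$ for real $|s|<\sigma/8$. By (e) it is at most $\sigma^{1.4k}$ for complex $|s|\le c\sigma$, with $c$ small. The left side of \eqref{coef} is therefore at most $\sigma^{1.4k}(c\sigma)^{1-j}$, and this is at most $1$ if $\sigma_0$ is small.

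\smallskip
\emph{Step 4: a moment.} By \eqref{hol} and \eqref{coef}, $|\ell_j(N|_\Sigma)|\le C_\eta r_6^{-j}$. Let $\sigma\le|y|\le r_4$. If $y\in S$, then Proposition \ref{pos}, applied after rescaling by $|y'|$, gives
$$\ell_j\big(E(\cdot,y)|_\Sigma\big)\ge cj^{-1}|y|^{2-n-j}.$$
If $y\notin S$, then $|\ell_j(E(\cdot,y)|_\Sigma)|\le C_\eta r_2^{-j}|y|^{2-n-j}$ by \eqref{hol}, and \eqref{off} applies. Since $\mu\ge0$ and $j<3k/2$, it follows that
\begin{equation}\label{moment}
\int_{B_{r_4}\setminus B_\sigma}|y|^{2-n-j}\mu(y)\,dy\le(1+C\eta)^k.
\end{equation}

\smallskip
\emph{Step 5: the new approximation.} Let $\Pi$ denote the Taylor polynomial at $0$ of degree $j-1$, and put $Q'=H+\Pi N$. By \eqref{hol}, the part of degree $i$ of $E(\cdot,y)$ is at most $C_\eta|y|^{2-n}(\|z\|/(r_1|y|))^i$. Treating the cases $r\le r_2|y|$ and $r>r_2|y|$ separately gives
$$\frac1{|B_r|}\int_{B_r}|E(\cdot,y)-\Pi E(\cdot,y)|\le C_\eta j\,|y|^{2-n}\Big(\frac r{r_2|y|}\Big)^j.$$
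With \eqref{moment} and \eqref{mass}, the mean of $|u-Q'|$ over $B_r$ is at most $(1+C\eta)^kr^j$ for $\sigma\le r\le r_5$. This is the integral bound in (ii).

Finally, $Q'-Q$ is bounded by $(1+C\eta)^k$ in $\Lie_{r_5}$, by \eqref{moment}, and by $e^{-ck}$ in $L^1(B_{1/2})$. As $\eta$ is small, interpolation and (e), applied in one coordinate at a time, bound it by $e^{-ck}$ in a fixed complex ball. The three circles theorem on complex lines through $0$ then bounds it by $e^{-\eta k}$ in $\Lie_{1-C\eta}$. Cauchy's estimates complete the proof of (ii).
\end{proof}

In the next two propositions
\begin{equation}\label{flat}
u\in P_{10}(M),\qquad|\nabla u-x_ne_n|\le\epsilon\ \text{ in }B_{10}.
\end{equation}
For a disc $B'\subset B_3'$ put
$$D(B')=|K\cap(B'\times(-1,1))|+\sup_{x'\in B'}\ \min_{|x_n|\le1}|\nabla u(x',x_n)|.$$
This quantity is monotone and subadditive, and $D(B_3')\le C\epsilon$.

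\begin{prop}\label{three}
There are an integer $R\ge4$ and $\theta\in(0,1)$ such that for every $\Lambda\ge1$ there are $\epsilon,T_0$ with the following property. Assume \eqref{flat}. Let $|x_0'|\le2$, $r\le1/R$, $T\ge T_0\log(1/r)$, and suppose $D(B_s'(x_0'))\le\epsilon s^{2n}$ for $r\le s\le1$. If
$$D(B'_{Rr}(x_0'))\le e^{-T}\quad\text{and}\quad D(B_r'(x_0'))\le e^{-\Lambda T/\theta},$$
then $D(B'_{3r}(x_0'))\le e^{-\Lambda T}$.
\end{prop}

\begin{proof}
Let $x_0$ minimize $|\nabla u|$ on the vertical segment over $x_0'$. Let $h_s$ be the replacement in $B_s(x_0)$, for dyadic $s\in[r,1]$. By (b) and (c), $|D^2(h_s-h_{s/2})|\le C\epsilon^{1/n}s$ in $B_{s/4}(x_0)$. Summing, and using (c) and (d) once more, gives as $\epsilon\to0$
$$|\nabla u(x)-(x-x_0)_ne_n|\le o(1)\max\{r,|x-x_0|\}\qquad\text{for }|x'|\le3,\ |x_n|\le1.$$
So over $B'_{Rr}(x_0')$, the points of $K$ and the vertical minima of $|\nabla u|$ have height within $r$ of that of $x_0$. The function $v=u_{x_0,r}$ is therefore $o(1)$-close to $x_n^2/2$ in $B_R$, and
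$$|K(v)\cap B_R|\le e^{-T/2},\qquad\delta(v)\le e^{-\Lambda T/(2\theta)}.$$

Put $\sigma=1/4$ and $\rho=24+1/\sigma_0$. By (b), $R\ge\rho$ can be fixed so that the replacement $Q$ of $v$ in $B_R$ is holomorphic in $\Lie_\rho$, with $D^2Q=A+o(1)$ there. By (c), $Q$ is a $(k,\sigma,o(1))$-approximation in $B_\rho$ with $k=cT$. Let $m$ be the least integer with $c_0k_m\ge2\Lambda T$. It depends only on $\Lambda$, and $k_m\le C\Lambda T$. Choose $\eta$ with $(1-\eta)^m\ge1/2$. Proposition \ref{newton} applies once $\theta$ is smaller than a constant independent of $\Lambda$. It gives $\delta(v_{\rho_m/4})\le e^{-2\Lambda T}$, and $\rho_m/4\ge3$.
\end{proof}

\begin{prop}\label{chain}
There are $\epsilon,N,\beta>0$ such that, if \eqref{flat} holds and $D(B_1')>0$, then $D(B'_{1/2})>0$. If in addition $D(B_s')\le\epsilon s^N$ for all $s\le1$, then $D(B_s')\ge\exp(-C_us^{-\beta})$ for all $s\le1$.
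\end{prop}

\begin{proof}
Put $T(t)=-\log D(B_t')$. This function is nonincreasing, and $T_*=T(3)$ is large when $\epsilon$ is small. Let $t_q=1+2^{-q}$. Since $T(1)<\infty$, there is a first $i\ge0$ with $T(t_{i+1})<2T(t_i)$. Then $T(t_q)\ge2^qT_*$ for $q\le i$.

Let $d_0=2^{-i-1}/R$. Define $s_l=t_{i+1}-ld_0$ for $-R\le l\le0$, and
$$s_{l+1}=s_l-d_l,\qquad d_l=\min\{d_0,s_l/2\}\qquad(l\ge0).$$
With $C_*=2/\theta$, the claim is that $T(s_{l+1})\le C_*T(s_l)$. This holds for $l<0$ by the choice of $i$. Suppose it holds below $l$ and fails at $l$.

Cover $B'_{s_l}$ by at most $Cd_l^{-n}$ discs $B'_{3d_l}(x_0')$ with $|x_0'|\le s_l-2d_l$. Since the steps are nonincreasing,
$$B'_{d_l}(x_0')\subset B'_{s_{l+1}},\qquad B'_{Rd_l}(x_0')\subset B'_{s_{l-R}}.$$
Take $\Lambda=2C_*^R$ and $T=2T(s_l)/\Lambda$. Then $T(s_{l-R})\ge T$ and $T(s_{l+1})>\Lambda T/\theta$. Proposition \ref{three} gives $e^{-T(s_l)}\le Cd_l^{-n}e^{-2T(s_l)}$. This is a contradiction, provided its remaining hypotheses hold and $T(s_l)/\log(1/d_l)$ is large.

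If $d_l=d_0$, then $T(s_l)\ge2^iT_*=T_*/(2Rd_0)$. Also $|x_0'|\le t_{i+1}$, and comparison with the discs $B'_{t_q}$ gives $D(B_s'(x_0'))\le\exp(-cT_*/s)$ for $d_0\le s\le1$. So the conditions hold when $T_*$ is large. Since $2d_0\le1/4$, this already proves the first assertion. If $d_l<d_0$, then $x_0'=0$ and the conditions follow from the additional assumption with $N$ large. Eventually $s_{l+1}=s_l/2$, so the second assertion holds with $\beta=\log_2C_*$.
\end{proof}

\begin{prop}\label{strong}
If $u=\frac12x_n^2+o(|x|^2)$ and $\delta(u_r)=O(r^N)$ for every $N$, then $0\in\Gamma_2$.
\end{prop}

\begin{proof}
After rescaling, \eqref{flat} holds and $D(B_s')\le\delta(u_s)\le\epsilon s^N$ for $s\le1$, with $\epsilon,N$ as in Proposition \ref{chain}. Suppose $D(B_1')=0$. Then $u$ is analytic near $0$, $D^2u(0)=A$, and every vertical segment meets $K$. So $K=\{\partial_nu=0\}$ near $0$, as claimed.

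Otherwise $\delta(u_s)\ge\exp(-C_us^{-\beta})$. Choose $\eta$ with $\frac98(1-\eta)^{\beta+1}\ge1$, and take $\kappa$ and an integer $k_0$ from Proposition \ref{newton}. By (c), the replacements $h_r$ satisfy $u-h_r=O(r^N)$ for every $N$. By (b), their Taylor coefficients at $0$ converge faster than any power of $r$. Hence $u$ has a Taylor expansion of every order at $0$.

For small $\rho$, the Taylor polynomial of degree $k_0$ is a $(k_0,\sigma,\kappa/2)$-approximation in $B_\rho$ for every $\sigma>0$. For each $m$ the hypotheses of Proposition \ref{newton} hold when $\sigma$ is small enough. Therefore
$$\delta(u_{\rho_m/4})\le\exp\big(-c_0k_0(9/8)^m\big)\le\exp(-c_u\rho_m^{-\beta-1}),$$
which is a contradiction for large $m$.
\end{proof}

\section{Linearization and the singular set}

Let $\mathcal W(B_r)$ consist of the $w\in H^1(B_r)$ that are even in $x_n$, harmonic in $B_r^+$, of class $H^2(B_s^+)$ for $s<r$, and whose traces from above satisfy
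$$\partial_nw\,\partial_iw=0\quad\text{a.e. on }B_r',\qquad i<n.$$
For $z\in\{x_n=0\}$ and nonconstant $w$ put
$$[w]_{z,r}=r^{-1-n/2}\|\nabla w\|_{L^2(B_r(z))},\qquad\mathcal N(z,r)=2+\frac{d\log[w]_{z,r}}{d\log r}.$$
This is a variant of Almgren's frequency.

\begin{prop}\label{lin}
The function $\mathcal N(z,r)$ is nondecreasing in $r$. There are dimensional constants $\gamma,\theta_0\in(0,1)$ such that $\mathcal N(z,r)\le1+2\gamma/3$ implies $\mathcal N(z,\theta_0r)\le1+\gamma/3$. The set $\{z:\mathcal N(z,0^+)\ge1+\gamma/2\}$ has dimension at most $n-2$.
\end{prop}

\begin{proof}
Let $a,b\in H^{1/2}(\R^{n-1})$ with $ab=0$ a.e. Since $|a|,|b|\in H^{1/2}$,
$$\int|a(\cdot+h)b|\le\big\||a|(\cdot+h)-|a|\big\|_{L^2}\big\||b|(\cdot+h)-|b|\big\|_{L^2}=o(|h|).$$
Hence $\langle\partial_ia,b\rangle=0$. Let $V$ be one of $\partial_iw$ with $i<n$, $\partial_nw$, or $v=(x-z)\cdot\nabla w$. On the hyperplane, $\partial_nV$ equals $\partial_i\partial_nw$, $-\sum_{i<n}\partial_i\partial_iw$, or $\partial_nw+(x'-z)\cdot\nabla'\partial_nw$, respectively. So the boundary term in Green's formula vanishes, and
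\begin{equation}\label{green}
\int_{\{x_n>0\}}\nabla V\cdot\nabla(\varphi V)=0\qquad\text{for }\varphi\in C_c^\infty.
\end{equation}
This gives a local $H^2$ estimate up to the hyperplane. Bounded subsets of $\mathcal W$ are therefore locally precompact in $H^1$, and their limits belong to $\mathcal W$.

Let $J=r^{2-n}\int_{B_r(z)}|\nabla w|^2$, and let a dot denote $r\,d/dr$, so that $\mathcal N=\dot J/(2J)$. By $v\,\partial_nw=0$ on the hyperplane and \eqref{green},
$$\dot J=2r^{2-n}\int_{B_r(z)}\nabla w\cdot\nabla v=2r^{1-n}\int_{\partial B_r(z)}v^2,\qquad\ddot J=4r^{2-n}\int_{B_r(z)}|\nabla v|^2.$$
Thus $\dot J^2\le J\ddot J$, and $\mathcal N$ is nondecreasing. If $\mathcal N$ equals a constant $\lambda$, then $\nabla w$ is homogeneous of degree $\lambda-1$.

Suppose $w$ is homogeneous of degree $\lambda\in(1,2)$. One of $\partial_nw$ and $\nabla'w$ vanishes on at least half of the equator, and neither vanishes identically. By \eqref{green}, each first derivative satisfies
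$$\int|\nabla_{S}V|^2=(\lambda-1)(\lambda+n-3)\int V^2$$
on the upper hemisphere. Poincar\'e's inequality gives $\lambda\ge1+\gamma$. The second assertion follows by compactness: if it failed, $\mathcal N$ would be almost constant on long ranges of scales, with values in $[1+\gamma/3,1+2\gamma/3]$.

Finally, $\mathcal N(z,0^+)$ is upper semicontinuous in $(w,z)$, and blow-ups are homogeneous of this degree. A function in $\mathcal W$ that is independent of $x'$ has degree $1$. Federer's reduction principle \cite[Appendix A]{Si} gives the last assertion.
\end{proof}

Call $U$ \emph{two-sided} if $F(D^2U)=1$ in $B_1$ and $\nabla U$ vanishes on an analytic hypersurface meeting $B_{1/2}$. Put
$$\E(u)=\inf\{\|\nabla u-\nabla U\|_{L^2(B_1)}:U\text{ two-sided}\}.$$
Suppose two-sided functions $U_k$ converge to $p\in\mathbb P$. Then $p$ has rank one. In the coordinates \eqref{norm}, $\nabla U_k$ vanishes by analyticity on the whole graph $\{\partial_nU_k=0\}$ in any fixed smaller ball, for large $k$.

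\begin{prop}\label{linearize}
There is $C_1$ with the following property. Let $u_k\in P_1(M)$ converge in $C^1(B_1)$ to $p\in\mathbb P$ of rank one, with normalizing map $\Phi$. Let $\epsilon_k>0$ satisfy $\E(u_k)\le\epsilon_k\to0$. Then, along a subsequence, there is $w\in\mathcal W(B_{1/C_1})$ with $[w]_{0,1/C_1}\le C_1$ such that, whenever $z_k\to z$, $\nabla p(z)=0$ and $|z|+r\le C_1^{-3}$, all limit points of $\epsilon_k^{-1}\E((u_k)_{z_k,r})$ lie between
$$C_1^{-1}[w]_{\Phi z,\,r/C_1}\quad\text{and}\quad C_1[w]_{\Phi z,\,C_1r}.$$
\end{prop}

\begin{proof}
Choose two-sided $U_k$ within $2\epsilon_k$ of $u_k$, and pass to the coordinates \eqref{norm}. All estimates are local, and the index $k$ is sometimes omitted. Let $\{x_n=g_k(x')\}$ be the critical set of $U_k$.

\smallskip
\emph{Step 1: second derivatives in $\Omega$.} Let $v=u-U$, $X=D^2v$ and $S_2(X)=(\tr X)^2-|X|^2$. Let $X'$ be the tangential block of $X$, $b$ the mixed column, and $t=\tr X'$. Then
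$$S_2(X)=2t\tr X-t^2-|X'|^2-2|b|^2.$$
In $\Omega$ one has $F(D^2U+X)=F(D^2U)$ and $D^2U=A+o(1)$. Convexity and smoothness of $F$ give
$$-o(1)|X|-C|X|^2\le\tr X\le o(1)|X|.$$
By Proposition \ref{convex}(ii), $t\ge-o(1)$. Considering the two signs of $t$ gives $t\tr X\le o(1)|X|^2$. Also $|X_{nn}|\le C(|X'|+|b|)$ by ellipticity. Hence $S_2(X)\le-c|X|^2$ in $\Omega$.

Almost everywhere in $K$ one has $X=-D^2U$, which has rank one on the graph of $g_k$. So $|S_2(X)|\le o(1)|\partial_nU|=o(1)|\partial_nv|$ there. As $S_2$ is a null Lagrangian,
$$\Big|\int\varphi^2S_2(D^2v)\Big|\le C_\varphi\int|\nabla v|^2$$
for a cutoff $\varphi$. Therefore
$$\int_\Omega\varphi^2|X|^2\le C_\varphi\epsilon_k^2+o(1)\int_K\varphi^2|\partial_nv|.$$
On the other hand, integration by parts gives $\int\varphi^2|\partial_nv|\,\partial_{nn}v=O(\epsilon_k^2)$, and $\partial_{nn}v\le-1/2$ a.e. in $K$. Thus
$$\int_K\varphi^2|\partial_nv|\le C_\varphi\epsilon_k^2+\int_\Omega\varphi^2|X|^2.$$
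Combining the two inequalities,
\begin{equation}\label{H2}
\int_\Omega\varphi^2|D^2v|^2\le C_\varphi\epsilon_k^2.
\end{equation}

\smallskip
\emph{Step 2: the limit.} Let $w_k=v/\epsilon_k$, normalized to have mean zero. Along a subsequence $w_k\to\bar w$ weakly in $H^1$ and smoothly off $\{x_n=0\}$. The limit is harmonic off the hyperplane, and is $H^2$ on each side by \eqref{H2}.

For $i<n$ the functions $b_i=-\partial_iU_k/\partial_nU_k$ are analytic and tend to $0$ in $C^1$. The functions
$$V_i=\partial_iw_k+b_i\partial_nw_k=\epsilon_k^{-1}(\partial_iu_k+b_i\partial_nu_k)$$
vanish on $K$, so they are bounded in $H^1$ by \eqref{H2}. Hence they converge to $\partial_i\bar w$ in $L^2$, together with their traces on the hyperplane.

Put $m_k(x')=\epsilon_k^{-1}\int\chi_K\,\partial_{nn}U_k\,dx_n$. Integrating $\partial_{nn}w_k$ vertically and using \eqref{H2} gives, for fixed small $\tau$ and large $k$,
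$$\|m_k+\partial_nw_k(\cdot,\tau)-\partial_nw_k(\cdot,-\tau)\|_{L^2}\le C\sqrt\tau.$$
So $-m_k$ converges in $L^2$ to the jump of $\partial_n\bar w$. The same integration bounds $\sup_{x_n}|\partial_nw_k|$ in $L^2(dx')$. Consequently $\nabla w_k\to\nabla\bar w$ strongly in $L^2$.

If $m_k(x')>0$, then $V_i$ vanishes at a point over $x'$ of height $o(1)$. Thus $V_i(\cdot,0)\to0$ in $L^2(\{m_k>0\})$, and $\int m_k|V_i(\cdot,0)|\to0$. It follows that the even part $w$ of $\bar w$ belongs to $\mathcal W$. The odd part is harmonic by reflection.

\smallskip
\emph{Step 3: comparison with $\E$.} Let $\psi(x')$ be a real polynomial. The Cauchy--Kovalevskaya theorem gives, in a ball independent of $k$ and $\psi$, a solution of $F(D^2U)=1$ whose gradient vanishes on the graph of $g_k+s\psi$. It is holomorphic and uniformly bounded for small complex $s$, and equals $U_k$ at $s=0$. Take $s=\epsilon_k$. The difference from $U_k$, divided by $\epsilon_k$, converges to the odd harmonic function $q$ with $\partial_nq=-\psi$ on the hyperplane. These functions approximate the odd part of $\bar w$. This proves the upper bound.

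Conversely, let $U_k'$ be competitors for $\E((u_k)_{z_k,r})$, scaled back, at distance $O(\epsilon_k)$ from $u_k$. Up to constants, $(U_k'-U_k)/\epsilon_k$ converges smoothly to a harmonic function $q$. The function $(\partial_i+b_i\partial_n)(U_k'-U_k)$ vanishes on the critical graph of $U_k'$. So $q$ is constant on the hyperplane, and hence odd up to a constant. The lower bound follows from the orthogonality of even and odd functions.
\end{proof}

\begin{prop}\label{slow}
There are $\epsilon_1>0$ and $\vartheta\le C_1^{-3}$, with $1/\vartheta$ an integer, such that the following holds. If $u\in P_1(M)$ and $\dist(u_r,\mathbb P)\le\epsilon_1$ in $C^1(B_1)$ for all $r\le1$, then
$$\E(u_{\vartheta r})\le\vartheta^{\gamma/2-1}\E(u_r)\qquad\text{for all }r\le1.$$
\end{prop}

\begin{proof}
Call $r$ slow if the inequality fails. The first claim is that for suitable $\vartheta$ and $\epsilon_0$, if $r$ is slow and both $\E(u_r)$ and $\dist(u_r,\mathbb P)$ are at most $\epsilon_0$, then $\vartheta r$ is slow.

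Otherwise there is a sequence of counterexamples $u_k$, with $r=1$, converging to some $p\in\mathbb P$ of rank one. Apply Proposition \ref{linearize} with $\epsilon_k=\vartheta^{1-\gamma/2}\E((u_k)_\vartheta)$. The limit satisfies
$$[w]_{0,1/C_1}\le C_1,\qquad[w]_{0,C_1\vartheta}\ge C_1^{-1}\vartheta^{\gamma/2-1},\qquad[w]_{0,\vartheta^2/C_1}\le C_1\vartheta^{\gamma-2}.$$
For small $\vartheta$, the first two inequalities give $\mathcal N(0,C_1\vartheta)\le1+2\gamma/3$. Proposition \ref{lin} then gives $[w]_{0,\vartheta^2/C_1}\ge c\,\vartheta^{\gamma/3-1}[w]_{0,C_1\vartheta}$. This contradicts the third inequality when $\vartheta$ is small, and the claim follows.

Assume also that $\vartheta^{\gamma/2-1}\ge2$. If some scale is slow, iterating the claim produces a slow $r$ with $\E(u_r)>\epsilon_0$. Then $\E(u_{\vartheta r})-\E(u_r)>\epsilon_0$. But $u_r$ and $u_{\vartheta r}$ are both within $C\epsilon_1/\vartheta$ of the same homogeneous polynomial. This is impossible for small $\epsilon_1$.
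\end{proof}

\begin{proof}[Proof of Theorem \ref{ucp}]
The blow-up at $x_0$ is $(\nabla\phi(x_0)\cdot x)^2$, so it belongs to $\mathbb P$ and has rank one. Translate $x_0$ to $0$ and normalize as in \eqref{norm}. By \eqref{int1}, $\nabla u-2\phi\nabla\phi=O(|x|^N)$ for every $N$. Hence $K\cap B_r$ lies within $O(r^N)$ of $\{\phi=0\}$, and $\nabla u=O(r^N)$ on that hypersurface. Thus $\delta(u_r)=O(r^N)$, and Proposition \ref{strong} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Work in a compact subset of $G$, so that $M$ is fixed. For $x\in\Gamma_*$ put $\E_k(x)=\E(u_{x,\vartheta^k})$. By Proposition \ref{dich}, $\dist(u_{x,r},\mathbb P)\to0$.

\smallskip
\emph{Finite order.} There is $N=N(x)$ such that $\E_k(x)\ge\vartheta^{Nk}$ for infinitely many $k$. Indeed, suppose $\E_k(x)$ decays faster than every such power. By (b), the Hessians at $x$ of almost minimizing two-sided functions converge. So $u$ has a unique blow-up at $x$, of rank one. By \eqref{int1} and the remark preceding Proposition \ref{linearize}, $\delta(u_{x,r})=O(r^N)$ for every $N$ in the coordinates \eqref{norm}. Proposition \ref{strong} gives $x\in\Gamma_2$, a contradiction.

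Fix $s\in(n-2,n)$, $\tau>0$ and $N$, and put $\Lambda=\vartheta^{-(N+2)/\tau}$. Call $k$ \emph{good} for $x$ if $\E_{k+1}(x)>\Lambda^{-1}\E_k(x)$. By Proposition \ref{slow}, $\E_{k+1}(x)\le\vartheta^{-1}\E_k(x)$ for large $k$. So if $N(x)\le N$, there are infinitely many $k$ such that at most $\tau k$ levels below $k$ are not good for $x$.

\smallskip
\emph{Covering at a good level.} Let $S$ be the set of $x\in\Gamma_*$ with $N(x)\le N$ and $\dist(u_{x,r},\mathbb P)\le\epsilon_2$ for all $r\le\vartheta^{k_1}$, where $k_1$ is large. Let $c_1=C_1^{-3}/2$. Given $\epsilon>0$, if $\epsilon_2\le\epsilon_1$ is small enough and $k\ge k_1$ is good for $x\in S$, then
\begin{equation}\label{content}
\mathcal H^s_\infty\big(S\cap B_{c_1\vartheta^k}(x)\big)\le\epsilon\,\vartheta^{ks}.
\end{equation}
To see this, take a sequence of counterexamples with $\epsilon_2\to0$, rescaled to unit size and denoted by $u_m$. They converge to some $p\in\mathbb P$, and the closures of the rescaled sets converge to a compact set $S_\infty\subset\{\nabla p=0\}$. It suffices to show that $\dim S_\infty\le n-2$. This is clear if $p$ has rank at least two.

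If $p$ has rank one, apply Proposition \ref{linearize} with $\epsilon_m=\E(u_m)$, which is positive by Proposition \ref{slow}. The limit $w$ is not constant, because the level is good. For $z\in S_\infty$, Proposition \ref{slow} at the approximating points gives $[w]_{\Phi z,r}=O(r^{\gamma/2-1})$ as $r\to0$. So $\mathcal N(\Phi z,0^+)\ge1+\gamma/2$, and Proposition \ref{lin} proves \eqref{content}.

\smallskip
\emph{The dimension bound.} Use nested grids of half-open cubes of side $\ell=c\vartheta^k$, where $c$ is small and $k$ is called the level. Start with the cubes of level $k_1$ that meet $S$, each with weight $\ell^s$, and subdivide repeatedly as follows.

If a cube of level $k$ contains a point of $S$ for which $k$ is good, use \eqref{content} to cover its intersection with $S$ by disjoint proper subcubes with $\sum\ell_i^s\le\ell^s$. Give them the fractions $(\ell_i/\ell)^s$ of its weight. Otherwise divide the cube into its $\vartheta^{-n}$ children and share the weight equally.

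Every disjoint family of the resulting cubes has bounded total weight. For $x\in S$ and infinitely many $k$, the first cube of level at least $k$ containing $x$ has weight at least $\ell^s\vartheta^{n\tau k}\ge c\,\ell^{s+n\tau}$. Hence $\mathcal H^{s+n\tau}(S)<\infty$. Countably many such sets $S$ cover $\Gamma_*$. Letting $s\to n-2$ and $\tau\to0$ gives $\dim\Gamma_*\le n-2$.

\smallskip
\emph{The set $\Gamma_2$.} Let $x_k\in\Gamma_2$ converge to $x_0\in G$. Suppose first that $x_0\notin K^*$. Then $u$ is analytic near $x_0$ and $D^2u(x_0)$ has rank one. In the coordinates \eqref{norm}, $\nabla u$ vanishes on an open part of the hypersurface $\{\partial_nu=0\}$, hence on all of it near $x_0$. So $x_0\in\Gamma_2$.

Suppose $x_0\in K^*$, and put $d_k=\dist(x_k,K^*)\to0$. A limit $v$ of $v_k=u_{x_k,d_k}$ solves $F(D^2v)=1$ in $B_1$, with $\nabla v(0)=0$ and $D^2v(0)$ of rank one. If $v\notin\mathbb P$, then $v$ is convex and $K(v)$ has positive measure near $0$, which is impossible. So $v\in\mathbb P$. In the coordinates \eqref{norm}, analyticity gives $D(B_c')=0$ for $v_k$ when $k$ is large. Finitely many applications of the first assertion of Proposition \ref{chain}, at doubling scales, show that $K(v_k)$ is null in any fixed ball for large $k$. This contradicts the definition of $d_k$. Thus $\Gamma_2$ is closed in $G$.

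Finally, let $G$ be a ball and $K$ compact. A component of $\Gamma_2$ would be a compact hypersurface bounding a region in $G$. On this hypersurface $u$ is constant, and just inside it $u$ is larger. This contradicts the maximum principle, since $F(D^2u)\ge0$.
\end{proof}

\end{document}
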